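\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amsthm,amssymb,enumitem}
\usepackage[textwidth=155mm,textheight=235mm,centering]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\setlist[enumerate,1]{label=\textup{(\roman*)},leftmargin=2.6em}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\OO}{\mathcal O}
\newcommand{\FF}{\mathcal F}
\newcommand{\WW}{\mathcal W}
\newcommand{\F}{\mathbb F}
\newcommand{\K}{\mathbb K}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bG}{\mathbf G}
\newcommand{\nrm}{\trianglelefteq}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Irr}{Irr}
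\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\sgn}{sgn}

\title[A reduction theorem for Brauer's $k(B)$-conjecture]{A reduction theorem for Brauer's $k(B)$-conjecture and a proof for primes at least $11$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Finite groups, blocks, Brauer's $k(B)$-conjecture, Gauss sums, fusion systems}

\begin{document}
\begin{abstract}
We reduce Brauer's $k(B)$-conjecture, for every prime $p$, to a numerical condition on blocks of quasi-simple groups. We verify this condition for $p\geq11$, so that $k(B)\leq|D|$ for all blocks of all finite groups at these primes. The reduction uses the blockwise Alperin weight conjecture, for which a proof was recently given. Its main step is independent of that result and of the classification of finite simple groups: a normal $p$-subgroup $Q$ increases the largest number of characters in a block by a factor of at most $|Q|$. This step rests on a virtual Brauer character made from Gauss sums.
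\end{abstract}
\maketitle

\section*{Background and main theorems}

Let $p$ be a prime and let $B$ be a $p$-block of a finite group, with defect group $D$. Brauer's $k(B)$-conjecture, Problem~20 of \cite{Bra63}, states that the number $k(B)$ of ordinary irreducible characters in $B$ is at most $|D|$. Brauer and Feit proved that $k(B)\leq|D|^2/4+1$ \cite{BF59}. For $p$-solvable groups, Nagao reduced the conjecture to the $k(GV)$-problem \cite{Nag62}. That problem was solved by Gluck, Magaard, Riese and Schmid \cite{GMRS04}, following work of Kn\"orr \cite{Kno84}, Gow \cite{Gow93}, and Robinson and Thompson \cite{RT96}. Results for particular defect groups are collected in \cite{Sam14}. Malle showed that for $p\geq5$ a block of a quasi-simple group is not a minimal counterexample \cite{Mal18}.

Reductions of the local-global counting conjectures to simple groups depend on control of the characters above normal $p$-sections. For the Alperin--McKay--Navarro conjecture, this is provided by Chen's Dade--Glauberman--Nagao correspondence with central defect \cite{Che26a}, which leads to the reduction theorem of \cite{Che26b}. We know of no reduction theorem for Brauer's inequality in the literature. Here even the case of a normal $p$-subgroup contains a non-coprime form of the $k(GV)$-problem; see \cite{GT05,GM13} for partial results on that problem.

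We write (AWC) for the assertion that every $p$-block has as many irreducible Brauer characters as conjugacy classes of weights. A proof of (AWC) for all finite groups and all primes is given in the preprint \cite{OAI26}. We use it as a quoted result and indicate each statement that depends on it. Kessar, Linckelmann, Lynd and Semeraro observed that (AWC) turns Brauer's conjecture into a question on fusion systems, which they left open \cite{KLLS19}.

Our main results are the following. Reduced blocks and the inductive $k(B)$ condition are defined in Section~\ref{sec:prelim}.

\begin{thmA}
Assume \textup{(AWC)}. Let $p$ be any prime and let $G$ be a finite group. Suppose that the inductive $k(B)$ condition holds for the reduced $p$-blocks of all quasi-simple groups whose simple quotient is involved in $G$. Then $k(B)\leq|D|$ for every $p$-block $B$ of $G$, where $D$ is a defect group of $B$.
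\end{thmA}

\begin{thmB}
Let $p\geq11$. Every reduced $p$-block of a quasi-simple group satisfies the inductive $k(B)$ condition. Hence, by \textup{(AWC)}, Brauer's $k(B)$-conjecture holds for all $p$-blocks of all finite groups.
\end{thmB}

We do not verify the condition for $p\leq7$. The classification of finite simple groups is used only for Theorem~B. The next result, on which Theorem~A is based, uses neither the classification nor (AWC).

\begin{thmC}
Let $p$ be any prime, let $Q$ be a normal $p$-subgroup of a finite group $G$, and let $B$ be a block of $G$ with defect group $D$. Then
\[
 k(B)\leq|Q|\cdot\max_\beta k(\beta),
\]
where $\beta$ runs over the blocks of subgroups of $G/Q$ that have a defect group contained in a conjugate of $D/Q$.
\end{thmC}

When $G/Q$ is a $p'$-group, the maximum is $1$ and the statement is the $k(GV)$-theorem.

The proof begins with Kn\"orr's class function $\delta(h)=|V:C_V(h)|$ attached to a module $V$ \cite{Kno84}. Gow, and Robinson and Thompson, used square roots of $\delta$ when $V$ is self-dual. We obtain a Hermitian square root for every $V$ from products of Gauss sums, of the kind computed by Kondo \cite{Kon63}. Averaging over its Galois conjugates bounds the number of \emph{blocks} of a group by the mean of $\delta$. The use of such means for Brauer's conjecture goes back to Murai \cite{Mur00}. As in \cite{Che26a}, all fibers over the characters of a $p$-subgroup are then studied through their reductions modulo $p$. The pieces that we count are the relative blocks of Rizo \cite{Riz18}.

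Section~\ref{sec:prelim} fixes notation and defines the inductive condition. Section~\ref{sec:gauss} constructs the square root. Section~\ref{sec:normal} proves Theorem~C and extends it to normal subgroups of the fusion system. Section~\ref{sec:reduction} proves Theorem~A, and Section~\ref{sec:classical} treats the classical groups. Section~\ref{sec:completion} completes the proof of Theorem~B and records consequences.

\section{Preliminaries}\label{sec:prelim}

We collect the facts on normal subgroups used below. Our references are \cite{Nav98,Lin18} for blocks and \cite{AKO11} for fusion systems.

\subsection{Blocks and class numbers}

All groups are finite. We fix a $p$-modular system $(\K,\OO,\F)$ with $\F$ algebraically closed and $\K$ sufficiently large. A block $b$ is identified with its idempotent, and $\lambda_b$ is its central character over $\F$. We write $G^0$ for the set of $p$-regular elements of $G$, and $k(G)$ for the class number.

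Let $N\nrm G$ and let $b$ be a block of $N$. We use the following facts.
\begin{enumerate}[label=(F\arabic*),leftmargin=3em]
\item The Fong--Reynolds correspondence, between the blocks of $G_b$ and of $G$ covering $b$, preserves numbers of characters, defect groups and fusion systems.
\item If $b$ is $G$-stable, a defect group $D$ of a covering block meets $N$ in a defect group of $b$. For some covering block, $DN/N$ is a Sylow $p$-subgroup of $G/N$ \cite[Chapter~9]{Nav98}.
\item If $\psi\in\Irr(b)$ has height zero, then $\lambda_b\bigl(\sum_{h\in N^0}\psi(h^{-1})h\bigr)\neq0$ \cite[Chapter~3]{Nav98}.
\item At most $k(G_\theta/N)$ irreducible characters of $G$ lie over a given $\theta\in\Irr(N)$. Also $k(G)\leq k(N)k(G/N)$, and $k(H)\leq|G:H|k(G)$ for $H\leq G$ \cite{Gal70}.
\end{enumerate}

\begin{lemma}\label{lem:semicont}
Let $A$ be an $\OO$-algebra, free of finite rank, with $\K\otimes A$ split semisimple. Suppose that $\F\otimes A$ is a direct product of block algebras $\beta_1,\dots,\beta_n$ of finite groups. Then $\K\otimes A$ has at most $\sum_ik(\beta_i)$ simple modules.
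\end{lemma}
\begin{proof}
The two numbers are the dimensions of $\K\otimes A/[A,A]$ and $\F\otimes A/[A,A]$.
\end{proof}

If a group $Y$ acts on a finite set $I$, put
\[
 k(I,Y)=\sum_{i\in I/Y}k(Y_i),
\]
where $i$ runs over orbit representatives.

\begin{lemma}\label{lem:nagao}
Let $Y$ act on $I$ and $J$, and let $Y_0\nrm Y$ act trivially on $J$. Then
\[
 k(I\times J,Y)\leq k(I,Y_0)\,k(J,Y/Y_0).
\]
In particular, $k(I,Y)\leq|I|\,k(Y)$.
\end{lemma}
\begin{proof}
Summing over the orbits on $J$, we may assume that $J$ is a point. By (F4),
\[
 k(Y_i)\leq k((Y_0)_i)\,|Y:Y_iY_0|\,k(Y/Y_0).
\]
The index is the number of $Y_0$-orbits in the $Y$-orbit of $i$. Now sum over $I/Y$.
\end{proof}

\subsection{Ramification groups}

An automorphism $\sigma$ of $N$ stabilizing $b$ is \emph{inner on $b$} if it induces an inner automorphism of $\OO Nb$. It is equivalent to require this for $\F Nb$. Indeed, the $\sigma$-twist of the regular bimodule is a $p$-permutation module, and such modules lift uniquely to $\OO$.

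If $b$ is $G$-stable, the elements of $G$ that are inner on $b$ form Dade's normal subgroup $G[b]$. We need two results from \cite{Dad73}; see also \cite[Theorems~3.5 and~3.13]{Mur13}.
\begin{enumerate}[label=(R\arabic*),leftmargin=3em]
\item The block idempotents of $G$ covering $b$ lie in $\OO G[b]$.
\item If $\sigma$ stabilizes a maximal $b$-Brauer pair $(D,e)$, then $\sigma$ is inner on $b$ if and only if it is inner on the block $e$ of $N_N(D,e)$.
\end{enumerate}

\subsection{Fusion systems and normal subgroups}

An abelian strongly closed subgroup of a saturated fusion system is normal in it \cite[Section~I.4]{AKO11}. The next lemma compares such subgroups for a block and a covered block. Part (i) is close to \cite{KS08}.

Suppose that $b$ is $G$-stable and covered by $B$. Let $(D,f)$ be a maximal $B$-Brauer pair and put $D_0=D\cap N$. Choose a block $e$ of $C_N(D_0)$ covered by $f_{D_0}$. Then $(D_0,e)$ is a maximal $b$-Brauer pair. If $R\nrm R'\leq D_0$ and $f_{R'}e_{R'}\neq0$, applying $\Br_{R'}$ shows that $f_Re_R\neq0$. Hence $f_R$ covers $e_R$ for every $R\leq D_0$. Let $\FF$ and $\FF_0$ be the fusion systems on $D$ and $D_0$.

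\begin{lemma}\label{lem:fusion}
\begin{enumerate}
\item If $O_p(\FF)=1$, then $O_p(\FF_0)=1$.
\item Suppose that $G/N$ is abelian. If $Q\leq D$ is strongly closed in $\FF$ and invariant under $\Aut(\FF)$, then $Q\cap N$ is strongly closed in $\FF_0$.
\item Suppose that $G/N$ is abelian and $R\leq D_0$. There is a group $\Omega\leq\Aut(R)$ containing $\Aut_\FF(R)$ and $\Aut_{\FF_0}(R)$ such that $[\Omega,\Omega]$ lies in both.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Let $Q=Z(O_p(\FF_0))$, let $R\leq Q$, and suppose that $(R,f_R)^g\leq(D,f)$. The block $f_{R^g}$ covers both $e_R^g$ and $e_{R^g}$. After multiplying $g$ by an element of $C_G(R^g)$, we therefore have $(R,e_R)^g\leq(D_0,e)$. By the Frattini argument, $g=hn$ with $h\in N_G(D_0,e)$ and $n\in N$. Now $h$ normalizes $Q$, and $n$ induces a morphism in $\FF_0$ on $R^h$. So $R^g\leq Q$. Thus $Q$ is abelian and strongly closed in $\FF$, and $Q=1$.

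For the other parts, note that $\Irr(G/N)$ acts by tensor product on Brauer pairs, preserving inclusion and commuting with conjugation. It is transitive on the blocks of $C_G(R)$ covering $e_R$.

(ii) Let $R\leq Q\cap N$ and $(R,e_R)^n=(R',e_{R'})$, with $n\in N$ and $R'\leq D_0$. Then $f_R^n=\mu f_{R'}$ for some $\mu\in\Irr(G/N)$. Hence $(D,\mu f)$ is a maximal $B$-Brauer pair, and its fusion system is $\FF$. Choose $y\in N_G(D)$ with $(\mu f)^y=f$. Then $y$ induces an automorphism of $\FF$, and $ny$ induces a morphism in $\FF$ on $R$. Therefore $R'\leq Q$.

(iii) Let $\Omega$ be the image of $U=N_G(R,e_R)$ in $\Aut(R)$. The image of $U\cap N$ is $\Aut_{\FF_0}(R)$, and that of the stabilizer $U_{f_R}$ is $\Aut_\FF(R)$. Clearly $[U,U]\leq N$. The action of $U$ on the blocks covering $e_R$ commutes with a transitive abelian group, so $[U,U]$ fixes $f_R$.
\end{proof}

\subsection{The inductive condition}

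Let $b$ be a block of a quasi-simple group $L$, with defect group $D$ and fusion system $\FF$. We call $b$ \emph{reduced} if $p\nmid|Z(L)|$, $D\neq1$ and $O_p(\FF)=1$. In this case $D$ is non-abelian. Let $X(b)$ be the quotient of $\Aut(L)_b$ by the automorphisms that are inner on $b$, and put $x(b)=|X(b)|_{p'}$. The group $X(b)$ is a section of $\Out(L)$ and acts on $\Irr(b)$.

\begin{definition}\label{def:ind}
A reduced block $b$ satisfies the \emph{inductive $k(B)$ condition} if
\begin{enumerate}
\item $k(\Irr(b),Y)\leq|D|\,|Y|_p$ for every $Y\leq X(b)$;
\item $p\,x(b)\leq|D|$ and $p\,x(b)^2k(b)\leq|D|^2$.
\end{enumerate}
\end{definition}

If $X(b)=1$, this is just Brauer's inequality for $b$. By Lemma~\ref{lem:nagao}, both parts follow from
\begin{equation}\label{eq:crude}
 x(b)\cdot\max\{k(b),p\}\leq|D|.
\end{equation}

\section{Gauss sums and Brauer characters}\label{sec:gauss}

We construct a virtual Brauer character of $\GL_n(p)$, with coefficients in $\Z[\zeta_p]$, whose squared absolute value is Kn\"orr's function. We then use it to count blocks.

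\subsection{A square root of Kn\"orr's function}

Fix a nontrivial character $\psi$ of $(\F_p,+)$, and let $\iota:\overline\F_p^\times\to\mathbb C^\times$ be the embedding that defines Brauer characters. Choose generators $\xi_m$ of the groups $\F_{p^m}^\times$, compatible under the norm maps. For $\lambda\in\F_{p^m}^\times$ put
\begin{equation}\label{eq:gauss}
 g_m(\lambda)=-\sum_{j\bmod(p^m-1)}\psi(\Tr\xi_m^j)\,\iota(\lambda)^j .
\end{equation}
This is the negative of a Gauss sum. Thus $g_m(1)=1$ and $g_m(\lambda^p)=g_m(\lambda)$. For $\lambda\neq1$ we have $|g_m(\lambda)|^2=p^m$, and $g_m(\lambda)\equiv0\pmod{1-\zeta_p}$. The Hasse--Davenport relation gives $g_{md}(\lambda)=g_m(\lambda)^d$; see \cite[Chapters~8 and~11]{IR90}.

For a $p$-regular $h\in\GL_n(p)$ define
\[
 \gamma(h)=\prod g_d(\lambda).
\]
The product runs over the irreducible factors of the characteristic polynomial of $h$, with multiplicity; $d$ is the degree of the factor and $\lambda$ is a root. With $V=\F_p^n$ we have
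\begin{equation}\label{eq:gamma}
 \gamma(1)=1,\qquad|\gamma(h)|^2=|V:C_V(h)|,\qquad\gamma(h)\equiv0\pmod{1-\zeta_p}\quad(h\neq1).
\end{equation}
The middle identity also holds for each Galois conjugate of $\gamma(h)$.

\subsection{Integrality}

Away from $p$, the next result can also be obtained from \cite{Kon63} and the description of Gelfand--Graev endomorphism algebras in \cite{LS23}. We give a direct proof.

\begin{proposition}\label{prop:integral}
The function $\gamma$ is a $\Z[\zeta_p]$-linear combination of irreducible Brauer characters of $\GL_n(p)$.
\end{proposition}
\begin{proof}
Put $G=\GL_n(p)$. The coefficients are the numbers $[\gamma,\Phi]$, where $\Phi$ is a projective indecomposable character. They are integral at the primes above $p$, since $|C_G(h)|_p$ divides $\Phi(h)$ for all $h\in G^0$. It suffices to show that they lie in $\Z[\zeta_p,1/p]$.

For $\mu\in\Z^n$, let $m_\mu(h)$ be the monomial symmetric Laurent polynomial of type $\mu$ in the lifted eigenvalues of $h$. Every simple $\F G$-module extends to the algebraic group $\GL_n$, so every Brauer character is an integral combination of the $m_\mu$. On $G^0$, the values of the Steinberg character $\St$ are powers of $p$ up to sign. Hence $1/\St$ is a polynomial in $\St$ over $\Z[1/p]$, and $\Phi$ is a $\Z[1/p]$-combination of the functions $\St\cdot m_\mu$. We show that $[\gamma,\St\cdot m_\mu]\in\Z[\zeta_p]$.

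For $w\in S_n$, let $T_w=\prod_c\F_{p^{|c|}}^\times$ be the maximal torus of type $w$, where $c$ runs over the cycles of $w$. We have
\[
 \St=\frac1{n!}\sum_{w\in S_n}\sgn(w)\Ind_{T_w}^G1;
\]
see \cite[Chapter~12]{DM91}. By the Hasse--Davenport relation, $\gamma((\lambda_c)_c)=\prod_cg_{|c|}(\lambda_c)$ on $T_w$.

For a word $u=(u_0,\dots,u_{m-1})$ of integers, put
\[
 j(u)=\sum_ru_rp^r,\qquad a(u)=\psi\bigl(\Tr\xi_m^{j(u)}\bigr).
\]
The value $a(u)$ is unchanged by rotating $u$. Norm compatibility gives $a(v^k)=a(v)^k$ for the $k$-fold concatenation $v^k$. For $\nu\in\Z^n$, let $\nu_c$ be the word read from $\nu$ along the cycle $c$. The monomial with exponent $\nu$ restricts on $T_w$ to the character $\prod_c\iota(\lambda_c)^{j(\nu_c)}$. By \eqref{eq:gauss}, its inner product with $\gamma$ is $\prod_c(-a(\nu_c))$. Therefore
\[
 [\gamma,\St\cdot m_\mu]=\frac{(-1)^n}{n!}\sum_{\nu\in S_n\mu}\ \sum_{w\in S_n}\ \prod_ca(\nu_c).
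\]

Take commuting variables $X_i$ for $i\in\Z$, and write $X^u=\prod_rX_{u_r}$. By the exponential formula, the last expression is $(-1)^n$ times the coefficient of $X^\mu$ in
\[
 \exp\Bigl(\sum_{m\geq1}\frac1m\sum_{u\in\Z^m}a(u)X^u\Bigr)=\prod_v\bigl(1-a(v)X^v\bigr)^{-1}.
\]
Here $v$ runs, up to rotation, over the words that are not proper powers. All coefficients of the product lie in $\Z[\zeta_p]$.
\end{proof}

\subsection{Counting blocks}

For a finite $\F_pY$-module $V$, put $\delta_V(h)=|V:C_V(h)|$ for all $h\in Y$. Let $\Gamma$ be the Galois group of a sufficiently large cyclotomic field.

\begin{proposition}\label{prop:count}
Let $V$ be a finite $\F_pY$-module with kernel $C$, and let $c$ be a $Y$-stable block of $C$. Let $\chi$ be a character of $Y$ such that $z=\sum_{h\in C^0}\chi(h^{-1})h$ satisfies $\lambda_c(z)\neq0$. Then the number of blocks of $Y$ covering $c$ is at most
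\[
 \frac1{|\Gamma|}\sum_{\tau\in\Gamma}\frac1{|Y|}\sum_{h\in Y}\delta_V(h)\,|\chi^\tau(h)|^2 .
\]
In particular, if $V$ is faithful, then $Y$ has at most $|Y|^{-1}\sum_h\delta_V(h)$ blocks.
\end{proposition}
\begin{proof}
Put $f(h)=\gamma(h_{p'})\chi(h)$, where $\gamma$ is evaluated on the matrix of $h_{p'}$ on $V$. If $\varphi$ is a Brauer character, then $h\mapsto\varphi(h_{p'})$ is a generalized character. By Proposition~\ref{prop:integral}, $f=\sum_{\theta\in\Irr(Y)}a_\theta\theta$ with algebraic integers $a_\theta$.

Let $\beta$ be a block covering $c$. By \eqref{eq:gamma},
\[
 \sum_{h\in Y^0}f(h^{-1})h\equiv z\pmod{J(\OO)Z(\OO Y)},
\]
and $\lambda_\beta(z)=\lambda_c(z)\neq0$. Hence $\sum_{h\in Y^0}f(h^{-1})\theta(h)\neq0$ for $\theta\in\Irr(\beta)$. Characters in different blocks are orthogonal on $Y^0$. So $a_{\theta}\neq0$ for some $\theta\in\Irr(\beta)$.

If $a$ is a nonzero cyclotomic integer, the mean of the numbers $|a^\tau|^2$ is at least their geometric mean, and so at least $1$. Thus the number of blocks $\beta$ is at most the mean over $\tau$ of
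\[
 \sum_\theta|a_\theta^\tau|^2=[f^\tau,f^\tau]=\frac1{|Y|}\sum_{h\in Y}\delta_V(h_{p'})|\chi^\tau(h)|^2 .
\]
Finally, $\delta_V(h_{p'})\leq\delta_V(h)$. For the last assertion take $\chi=1$.
\end{proof}

\section{Normal $p$-subgroups}\label{sec:normal}

We first prove Theorem~C. We then show that, under (AWC), a normal subgroup of the fusion system may be taken to be normal in the group.

\subsection{Character fibers over a normal $p$-subgroup}

\begin{proof}[Proof of Theorem~C]
We use induction on $|Q|$ and assume that $Q\neq1$. Put $V=\Omega_1(Z(Q))$ and $C=C_G(V)$, so that $Q\leq C$. Let $c$ be a block of $C$ covered by $B$. By (F1), we may assume that $c$ is $G$-stable.

If $C\leq Y\leq G$, the block idempotents of $Y$ lie in $\OO C$, because $V$ is a normal $p$-subgroup of $Y$. So $c$ is also a block of $Y$, and $B=c$. A defect group $R$ of $c$ in $Y$ satisfies $\Br_R(c)\neq0$, and hence lies in a conjugate of $D$. Let bars denote images modulo $V$. Since $V\leq Z(C)$, the idempotent $\bar c$ is a block of $\bar C$.

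For $\lambda\in\Irr(V)$ put
\[
 A_\lambda=\OO G_\lambda c\big/\bigl(v-\lambda(v):v\in V\bigr).
\]
This algebra is free over $\OO$. By the Clifford correspondence, the characters of $B$ over $\lambda$ correspond to the simple modules of $\K\otimes A_\lambda$. The algebra $\F\otimes A_\lambda=\F\bar G_\lambda\bar c$ is the product of the blocks $\beta$ of $\bar G_\lambda$ covering $\bar c$. Let $n_\lambda$ be their number. Each such $\beta$ has a defect group inside a conjugate of $\bar D$ \cite[Theorem~9.9]{Nav98}. By induction, $k(\beta)\leq|Q:V|\,m$, where $m$ is the maximum in the theorem. Lemma~\ref{lem:semicont} now gives
\[
 k(B)\leq|Q:V|\,m\sum_{\lambda\in\Irr(V)/G}n_\lambda .
\]
It remains to prove that $\sum n_\lambda\leq|V|$.

By (F2), some block of $\bar G$ covering $\bar c$ has a defect group that maps onto a Sylow $p$-subgroup of $\bar G/\bar C$. Let $\chi$ be a character of height zero in this block. Then $\chi(1)_p$ is the $p$-part of the degree of a height-zero character of $\bar c$. So $\chi_{\bar C}$ is a sum of conjugate height-zero characters of $\bar c$, and the number of summands is prime to $p$. As $\bar c$ is stable, the summands all give the same value in (F3). Hence $\chi$ satisfies the hypothesis of Proposition~\ref{prop:count} for every $Y=\bar G_\lambda$.

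Each $h\in\bar G$ fixes exactly $|C_V(h)|$ characters of $V$. Therefore, for every $\tau\in\Gamma$,
\[
 \sum_{\lambda\in\Irr(V)/G}\frac1{|\bar G_\lambda|}\sum_{h\in\bar G_\lambda}\delta_V(h)|\chi^\tau(h)|^2
 =\frac1{|\bar G|}\sum_{h\in\bar G}|C_V(h)|\,\delta_V(h)|\chi^\tau(h)|^2=|V|.
\]
Proposition~\ref{prop:count} gives $\sum n_\lambda\leq|V|$.
\end{proof}

\subsection{Normal subgroups of the fusion system}

A block $B$ with fusion system $\FF$ determines K\"ulshammer--Puig classes $\alpha_R\in H^2(\Aut_\FF(R),\F^\times)$ for the $\FF$-centric subgroups $R$. These are compatible: if $R\leq R'$ are centric, then $\alpha_R$ and $\alpha_{R'}$ have the same pullback to the stabilizer of $R$ in $\Aut_\FF(R')$ \cite[Theorem~8.14.5]{Lin18}. Under (AWC), the number $k(B)$ depends only on the pair $(\FF,\alpha)$ \cite[Sections~1 and~4]{KLLS19}.

\begin{proposition}\label{prop:awc}
Assume \textup{(AWC)}. Let $(D,e)$ be a maximal $B$-Brauer pair, with fusion system $\FF$, and let $Q\nrm\FF$. Then the block $e_Q$ of $N=N_G(Q,e_Q)$ has defect group $D$, and $k(e_Q)=k(B)$.
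\end{proposition}
\begin{proof}
The block $e_Q$ of $N$ has defect group $D$ and fusion system $N_\FF(Q)=\FF$. Let $\alpha'$ be its family of classes. If $R$ is centric and contains $Q$, then $N_G(R,e_R)\leq N$. Hence $\alpha'_R=\alpha_R$.

For an arbitrary centric $R$, every $\FF$-automorphism of $R$ extends to $RQ$. So the stabilizer of $R$ in $\Aut_\FF(RQ)$ maps onto $\Aut_\FF(R)$. The kernel is a $p$-group, since $R$ is centric. Inflation along such a map is injective on $H^2(-,\F^\times)$. Compatibility therefore gives $\alpha'_R=\alpha_R$, and the result follows.
\end{proof}

\section{The reduction to quasi-simple groups}\label{sec:reduction}

We separate the part of a group that acts on a normal block by inner automorphisms. What remains is a counting problem for an action on a product of sets.

\subsection{Characters above the ramification group}

A block is \emph{quasi-primitive} if every block of a normal subgroup that it covers is stable.

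\begin{lemma}\label{lem:dade}
Let $B$ be a quasi-primitive block of $G$ with defect group $D$, covering a block $b$ of $N\nrm G$. Put $M=G[b]$. There is a block $\beta$ of a central $p'$-extension of $M/N$, with defect group $D_\beta$, such that
\[
 k(B)\leq k(\beta)\,k(\Irr(b),G/M),\qquad|D|=|D\cap N|\,|D_\beta|\,|G/M|_p .
\]
\end{lemma}
\begin{proof}
Put $R=Z(\OO Nb)$. For $g\in M$, choose a unit $u_g$ of $\OO Nb$ inducing the same automorphism as $g$. The centralizer of $\OO Nb$ in $\OO Mb$ is
\[
 C=\bigoplus_{gN\in M/N}R\,u_g^{-1}g.
\]
The ring $R$ is central in $C$, and $\OO Mb\cong\OO Nb\otimes_RC$. The quotient $C/J(R)C$ is a twisted group algebra of $M/N$ over $\F$. It is therefore a sum of blocks of a central $p'$-extension of $M/N$. These blocks correspond bijectively to the blocks of $M$ covering $b$ \cite{Dad73}. Let $\beta$ correspond to the block $B_M$ covered by $B$.

The simple $B_M$-modules are the tensor products of a simple $b$-module and a simple $\beta$-module. Comparing the least $p$-parts of their dimensions gives $|D\cap M|=|D\cap N||D_\beta|$. By (R1), $B$ is the only block covering $B_M$. So (F2) gives $|D:D\cap M|=|G/M|_p$.

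Each $\theta\in\Irr(b)$ is $M$-invariant. The characters of $M$ over $\theta$ correspond to the simple modules of $\K\otimes_RC$, where $R$ acts on $\K$ through $\omega_\theta$. The $\OO$-form $\OO\otimes_RC$ has reduction $C/J(R)C$. By Lemma~\ref{lem:semicont}, the set $I_\theta$ of characters of $B_M$ over $\theta$ has at most $k(\beta)$ elements. By (F4) and Lemma~\ref{lem:nagao}, the number of characters of $B$ over $\theta$ is at most
\[
 k(I_\theta,G_\theta/M)\leq k(\beta)\,k(G_\theta/M).
\]
Summing over the orbits of $\theta$ completes the proof.
\end{proof}

\subsection{A minimal counterexample}

\begin{proof}[Proof of Theorem~A]
The hypothesis passes to sections and to central extensions. Choose a counterexample $(G,B)$ with $|G:Z|$ minimal, where $Z=O_{p'}(Z(G))$. Let $\FF$ be its fusion system. By (F1), $B$ is quasi-primitive.

Suppose that $Q=O_p(\FF)\neq1$. Proposition~\ref{prop:awc} and Theorem~C give $k(B)\leq|Q|\max k(\beta)$. By minimality, each $k(\beta)$ is at most $|D/Q|$, a contradiction. So $O_p(\FF)=1$, and in particular $O_p(G)=1$.

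Let $Z<N\nrm G$, let $b$ be the block of $N$ covered by $B$, and put $Y=G/G[b]$. Lemma~\ref{lem:dade} and minimality give
\begin{equation}\label{eq:contra}
 k(\Irr(b),Y)>|D\cap N|\,|Y|_p .
\end{equation}
If $b$ had defect zero, then $Y=1$ and both sides would be $1$. So no such $b$ has defect zero. It follows that the Fitting subgroup of $G$ is $Z$. Since $G\neq Z$, the group $G$ has a component.

Let $L_1,\dots,L_t$ be a conjugacy class of components, and take $N=L_1\cdots L_tZ$. The centers of the $L_i$ are $p'$-groups. So the algebra of $b$ is the tensor product of the algebras of conjugate blocks $b_i$ of the $L_i$, and its fusion system is the product of theirs. By Lemma~\ref{lem:fusion}(i), the blocks $b_i$ are reduced. Write $d$ for the order of a defect group of $b_1$, and put $x=x(b_1)$. Then $|D\cap N|=d^t$, and $I=\Irr(b)$ is the product of the sets $I_i=\Irr(b_i)$.

The group $G[b]$ fixes $I$ pointwise and $|I_i|\geq2$, so it normalizes each $L_i$. Let $K\nrm Y$ be the kernel of the action on the components, and put $T=Y/K\leq S_t$. By the Krull--Schmidt theorem for bimodules, a tensor product of automorphisms is inner only if each factor is inner. Hence $K\leq\prod_iX(b_i)$.

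For $\theta\in I$ let $T_\theta$ be the image of $Y_\theta$ in $T$. By minimality, each block of $T_\theta$ has at most $|T|_p$ characters. Apply Proposition~\ref{prop:count} to the permutation module $\F_p^t$, and write $\delta$ for its function. With (F4), we obtain
\[
 k(Y_\theta)\leq k(K_\theta)\,\frac{|T|_p}{|T_\theta|}\sum_{s\in T_\theta}\delta(s).
\]
Multiply by $|Y_\theta|/|Y|$ and sum over $\theta\in I$. This gives
\begin{equation}\label{eq:top}
 k(I,Y)\leq\frac{|T|_p}{|T|}\sum_{s\in T}\delta(s)\,k(I(s),K),
\end{equation}
where $I(s)$ is the union of the $K$-orbits fixed by $s$.

Suppose that $s$ moves $m$ components, in $c$ cycles of length at least $2$. Then $\delta(s)=p^{m-c}$. Write $I=I'\times I''$ for the products over the fixed and the moved components. Let $K_0$ be the kernel of the projection of $K$ to the moved components. Let $J$ be the union of the $K$-orbits on $I''$ fixed by $s$. Then $I(s)\subseteq I'\times J$, and Lemma~\ref{lem:nagao} gives
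\[
 k(I(s),K)\leq k(I',K_0)\,k(J,K/K_0).
\]
Applying that lemma one component at a time, with Definition~\ref{def:ind}(i), we find that $k(I',K_0)\leq d^{t-m}|K_0|_p$.

The number of $K$-orbits in $J$ is the mean number of fixed points on $I''$ of the elements of the coset $s$. So it is at most $k(b_1)^c$, and
\[
 k(J,K/K_0)\leq|K/K_0|\,k(b_1)^c\leq|K/K_0|_p\,x^mk(b_1)^c .
\]
By Definition~\ref{def:ind}(ii),
\[
 p^{m-c}x^mk(b_1)^c=\bigl(px^2k(b_1)\bigr)^c(px)^{m-2c}\leq d^m .
\]
Thus every summand in \eqref{eq:top} is at most $d^t|K|_p$. Hence $k(I,Y)\leq d^t|Y|_p$, contrary to \eqref{eq:contra}.
\end{proof}

\section{Blocks of classical groups}\label{sec:classical}

We prove \eqref{eq:crude} for classical groups in characteristic different from $p$. Throughout this section, $p\geq11$.

\subsection{A partition estimate}

Let $P(y)=\prod_{n\geq1}(1-y^n)^{-1}$. Define $\kappa(u,w)$ to be the coefficient of $y^w$ in $\prod_{j\geq0}P(y^{p^j})^u$, and put $\kappa(u,w)=0$ if $w\notin\Z$.

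\begin{lemma}\label{lem:kappa}
If $u\geq p$ and $w\geq p$, then
\[
 4(p-1)^2\kappa(u,w)\leq\tfrac16u^w,\qquad4(p-1)^2w^3\kappa(u,w/p)\leq\tfrac1{12}u^w .
\]
\end{lemma}
\begin{proof}
The series $g(y)=\sum_j\log P(y^{p^j})$ has nonnegative coefficients and no constant term. So $g(y)/y$ is increasing. Direct evaluation gives $g(4/11)<0.671$. Taking $y=4/u$, we obtain for every integer $v\geq0$
\[
 \kappa(u,v)\leq(u/4)^ve^{u\,g(4/u)}\leq(u/4)^ve^{7.381}<1610\,(u/4)^v .
\]
The first claim follows from $6\cdot6440(p-1)^2\leq4^p$. For $w=pv$, the second follows from $12\cdot6440(p-1)^2(pv)^3\leq p^{(p-1)v}$. Both inequalities hold for $p=11$ and $v=1$, and persist as $p$ and $v$ increase.
\end{proof}

\subsection{Automorphisms of a block}

\begin{lemma}\label{lem:auto}
Let $b$ be a block of a quasi-simple group $L$, with maximal Brauer pair $(D,e)$. Let $A$ be a characteristic subgroup of $D$ with $C_D(A)=A$. Let $W$ and $\WW$ be the groups of automorphisms of $A$ induced by the stabilizers of $(A,e_A)$ in $L$ and in $\Aut(L)$. Then
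\[
 x(b)\leq|\WW:[W,W]|_{p'}.
\]
\end{lemma}
\begin{proof}
Put $C=C_L(A)$ and $N=N_L(A,e_A)$. Let $U$ be the stabilizer of $(A,e_A)$ in $\Aut(L)$, and let $U_0=C_U(A)$. By the Frattini argument, $U$ maps onto $X(b)$. The quotient of $X(b)$ by the image of $U_0$ is a quotient of $\WW/W$.

The block $e_A$ of $C$ has central defect group $A$. So $\F Ce_A$ is a full matrix algebra over the local ring $\F A$; see \cite[Section~2]{Che26a}. Each $\sigma\in U_0$ therefore acts on $\F Ce_A$ as conjugation by a unit. Correcting by this unit, we obtain an automorphism $\sigma'$ of $\F Ne_A$ that fixes $\F Ce_A$ pointwise.

Since $\sigma$ acts trivially on $N/C=W$, we have $\sigma'(ne_A)=z_nne_A$ for a $1$-cocycle $z$ of $W$ with values in
\[
 (\F A)^\times=\F^\times\times(1+J(\F A)).
\]
Its first component is a character $\omega_\sigma$ of $W$, independent of the chosen unit. The map $\omega:U_0\to\Hom(W,\F^\times)$ is a homomorphism.

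If $\omega_\sigma=1$, then $\sigma'$ has $p$-power order. So some power $\sigma^{p^j}$ is inner on the block $e_A$ of $N$. After multiplication by an inner automorphism from $N$, it stabilizes $(D,e)$. As $N_L(D,e)\leq N$, two applications of (R2) show that it is inner on $b$. Thus $\ker\omega$ maps to a $p$-subgroup of $X(b)$, and the bound follows.
\end{proof}

\subsection{Defect groups and numbers of characters}

Let $\bG$ be simple, simply connected and of classical type over $\F_q$, where $p\nmid q$, with Frobenius map $F$. Assume that $p$ divides the order of its Weyl group. Let $\bG\leq\wt\bG$ be a regular embedding, with $\wt\bG=\GL_n$ in type $A$. Put $L_0=\bG^F$ and $\wt L=\wt\bG^F$.

Let $\wt B$ be a block of $\wt L$ in the series of a semisimple $p'$-element $s$. By Enguehard \cite[Theorem~1.4]{Eng13}, it has the same number of characters, defect group and Brauer category as a unipotent block of a connected reductive group dual to the centralizer of $s$. Central isogenies of $2$-power degree do not affect these invariants. Up to such isogenies, this group is a product of a torus, general linear and unitary groups, and at most two symplectic or special orthogonal groups.

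The unipotent blocks of these groups are described in \cite{FS82,Bro86,FS89,CE94,CE99}, and their characters are counted in \cite{Ols84} and \cite[Section~5]{Mal18}. We obtain an abelian $p$-group $T$ and, for each factor, a weight $w_i$, a power $u_i\geq p$ of $p$, and a divisor $c_i$ of $p-1$, with the following properties.
\begin{enumerate}[label=(U\arabic*),leftmargin=3em]
\item The defect group is $\wt D=T\times\prod_i(A_i\rtimes P_i)$. Here $A_i=(\Z/u_i)^{w_i}$, and $P_i$ is a Sylow $p$-subgroup of $S_{w_i}$.
\item The fusion system $\wt\FF$ is the product of the trivial system on $T$ and systems on the factors $A_i\rtimes P_i$. The automizer $W_i$ of $A_i$ is the monomial group $G(c_i,1,w_i)$ or its subgroup $G(c_i,2,w_i)$. If $c_i=1$, the diagonal subgroup of $A_i$ is central in $\wt\FF$.
\item $k(\wt B)\leq4|T|\prod_i\kappa(u_i,w_i)$.
\end{enumerate}
To explain (U3), the count for one factor is the coefficient of $y^{w}$ in
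\[
 P(y)^{c+(u-1)/c}\prod_{j\geq1}P(y^{p^j})^{(u-u/p)/c},
\]
up to a factor of at most $2$ for an even-dimensional orthogonal group. All exponents here are at most $u$.

\begin{proposition}\label{prop:classical}
Every reduced block $b$ of a quotient $L$ of $L_0$ satisfies \eqref{eq:crude}.
\end{proposition}
\begin{proof}
Put $Z_p=O_p(Z(L_0))$. Inflating along a central $p'$-subgroup, we may assume that $L=L_0/Z_p$. Let $b_0$ be the block of $L_0$ dominating $b$, and let $\wt B$ cover $b_0$. By (F1), Lemma~\ref{lem:fusion} applies to $\wt B$ and $b_0$. We may take $D=(\wt D\cap L_0)/Z_p$. Number the factors so that $w_i\geq p$ exactly when $i\leq r$. Since $D$ is non-abelian, $r\geq1$.

\smallskip\noindent\emph{Step 1: the toral subgroup.}
Put $\wt A=T\times\prod_iA_i$ and $A=(\wt A\cap L_0)/Z_p$. For $i\leq r$, the group $S_i=[W_i,W_i]$ is perfect. It consists of the even permutations and the diagonal matrices of determinant $1$ with entries in $\mu_{c_i}$. The product $S=S_1\times\dots\times S_r$ is generated by the $p$-elements of $\prod_iW_i$.

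As $\wt L/L_0$ is abelian, $[\wt A,S]\leq L_0$. The $S_i$-module $[A,S_i]$ has a simple head $V_i$. This is the natural monomial module if $c_i>1$, and the fully deleted permutation module if $c_i=1$. In both cases it is faithful and absolutely irreducible.

An element of $\wt D\setminus\wt A$ has a Jordan block of size at least $p-2$ on some $V_i$. So it does not act quadratically on $\wt A$ or on $A$, and it lies in no abelian normal subgroup of $\wt D$; the same holds for its image in $D$ if it lies in $L_0$. Hence $\wt A$ and $A$ are characteristic and self-centralizing in $\wt D$ and $D$, respectively.

By (U2), the abelian group $Q=C_{\wt A}(S)$ is strongly closed in $\wt\FF$. It is also invariant under $\Aut(\wt\FF)$. Since $b$ is reduced, Lemma~\ref{lem:fusion}(ii) gives $Q\cap L_0=Z_p$. As $S$ is perfect and $Z_p$ is central, it follows that
\begin{equation}\label{eq:nofix}
 C_A(S)=1.
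\end{equation}
For $i>r$ we have $A_i\leq Q$, so $[A_i,W_i]\leq Z_p$. As $W_i$ is a $p'$-group, it is trivial. Thus $w_i\leq1$ and $\kappa(u_i,w_i)=|A_i|$ for $i>r$.

\smallskip\noindent\emph{Step 2: automorphisms.}
Define $W$ and $\WW$ as in Lemma~\ref{lem:auto}. By the extension axiom, the $\wt\FF$-automorphisms of $\wt A\cap L_0$ are induced by $\prod_iW_i$. Lemma~\ref{lem:fusion}(iii) then shows that $S$ is the last term of the derived series of $W$. Since $\Out(L)$ is solvable, $S$ is also the last term of the derived series of $\WW$. So $\WW$ permutes the groups $S_i$ and acts on $\bigoplus_iV_i$.

The kernel of this action is a $p$-group. Indeed, a $p'$-element $\sigma$ in the kernel centralizes $S$. It is trivial on the head of each $[A,S_i]$, and hence on $[A,S]$. The three subgroups lemma and \eqref{eq:nofix} give $[A,\sigma]=1$.

The index of $S_i$ in its normalizer in $\GL(V_i)$ is at most $2(p-1)$. If $c_i=1$, this follows from Schur's lemma, since the automorphism group of the alternating group is $S_{w_i}$. If $c_i>1$, the normalizer permutes the weight spaces of the diagonal subgroup of $S_i$. It is thus monomial, and conjugating $3$-cycles shows that it equals $\F_p^\times\cdot G(c_i,1,w_i)$.

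A solvable permutation group of degree $r$ has order at most $24^{(r-1)/3}\leq3^{r-1}$ \cite{Dix67}. Lemma~\ref{lem:auto} now gives
\begin{equation}\label{eq:xbound}
 x(b)\leq(2(p-1))^r\,3^{r-1}.
\end{equation}
Since $|D|\geq\prod_i|V_i|\geq p^{9r}$, we have $p\,x(b)\leq|D|$.

\smallskip\noindent\emph{Step 3: restriction of characters.}
Let $\Lambda$ be the Sylow $p$-subgroup of $\Irr(\wt L/L_0)$. Let $I_0$ be the set of characters of $\wt B$ that are trivial on $Z_p$. The group $\Lambda$ acts on $I_0$ without changing restrictions to $L_0$, and every character of $b$ lies under a member of $I_0$.

The constituents of $\chi\in I_0$ that lie in $b$ form one orbit under $\wt L_{b_0}$. The $p'$-part of its length is at most $x(b)$. The $p$-part is at most $|\Lambda_\chi|$, since the total number of constituents divides the number of linear characters of $\wt L/L_0$ fixing $\chi$. Hence
\[
 k(b)\leq x(b)\sum_{\chi\in I_0}|\Lambda_\chi|^2/|\Lambda|.
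\]
As $|\wt D|\leq|\Lambda||Z_p||D|$, we obtain
\begin{equation}\label{eq:restr}
 \frac{k(b)}{|D|}\leq x(b)\,\frac{\Sigma}{|\wt D|},\qquad\text{where }\Sigma=|Z_p|\sum_{\chi\in I_0}|\Lambda_\chi|^2 .
\end{equation}
We claim that
\begin{equation}\label{eq:sigma}
 \Sigma\leq4|T|\Bigl((w_1)_p\,\kappa(u_1,w_1)+w_1^3\,\kappa(u_1,w_1/p)\Bigr)\prod_{i\geq2}\kappa(u_i,w_i).
\end{equation}

If $Z_p=1$, then $L_0Z(\wt L)$ has index prime to $p$ in $\wt L$. So $\Lambda$ acts freely, and \eqref{eq:sigma} follows from (U3).

Otherwise $\wt L=\GL_n(\varepsilon q)$ and $p$ divides $q-\varepsilon$. The centralizer of $s$ is a product of general linear or unitary groups $H_i$ of degree $w_i$, and all $c_i$ equal $1$. By \cite{FS82}, the characters of $\wt B$ are labelled by the classes of pairs $(t,\mu)$. Here $t\in\prod_iH_i$ is a $p$-element, and $\mu$ is a unipotent character of the centralizer of $st$.

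Identify $\Lambda$ with the cyclic group of scalar $p$-elements. It acts on labels by multiplying $t$. A label lies in $I_0$ if and only if $\det t$ lies in the subgroup of index $|Z_p|$ of $\Lambda$. The group $O_p(Z(H_1))$ also acts by multiplying $t$, and its determinants form a subgroup of index at most $(w_1)_p$ in $\Lambda$. So any set of labels stable under this group has a proportion of at most $(w_1)_p/|Z_p|$ in $I_0$. We apply this to the labels with $\Lambda_\chi=1$ and to those with $\Lambda_\chi\neq1$.

The group $\Lambda_\chi$ permutes the $w_1$ eigenvalues of the first component of $t$ freely, so $|\Lambda_\chi|\leq w_1$. If $\Lambda_\chi\neq1$, the first component of the label is fixed by the scalars of order $p$. It then assigns partitions to the orbits of the group generated by these scalars and the Frobenius map on the $p$-power roots of unity. These orbits have sizes $p^j$ with $j\geq1$, and there are at most $u_1$ of each size. So there are at most $\kappa(u_1,w_1/p)$ such first components. This proves \eqref{eq:sigma}.

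\smallskip\noindent\emph{Step 4: the estimate.}
We have $|\wt D|=|T|\prod_iu_i^{w_i}(w_i!)_p$. Moreover, $(w_1)_p\leq(w_1!)_p$, and $(w_i!)_p\geq11$ for $i\leq r$. Combining \eqref{eq:xbound}, \eqref{eq:restr}, \eqref{eq:sigma} and Lemma~\ref{lem:kappa}, we get
\[
 \frac{x(b)k(b)}{|D|}\leq4\Bigl(\frac16+\frac1{12}\Bigr)\Bigl(\frac9{6\cdot11}\Bigr)^{r-1}\leq1 .\qedhere
\]
\end{proof}

\section{Proof of Theorem B and consequences}\label{sec:completion}

We treat the remaining quasi-simple groups, and then derive bounds that hold at every prime.

\subsection{The remaining quasi-simple groups}

\begin{proof}[Proof of Theorem~B]
Let $b$ be a reduced block of $L$, with defect group $D$, and put $S=L/Z(L)$. We prove \eqref{eq:crude}. Since $D$ is non-abelian, $|D|\geq p^3$. Also $x(b)\leq|\Out(S)|$, and $k(b)\leq k(S)$ by (F4).

If $S$ is sporadic, then $k(S)\leq194$ and $|\Out(S)|\leq2$, so \eqref{eq:crude} holds.

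If $S$ is alternating, then $b$ has weight $w\geq p$. Hence $|D|\geq p^w$ and $x(b)\leq2$. The characters of $b$ are labelled by the partitions, or bar partitions, with a fixed core and weight $w$. There are at most $\kappa(p,w)$ labels, and each gives at most two characters \cite{Ols93}. By Lemma~\ref{lem:kappa}, $4\kappa(p,w)\leq p^w$, and \eqref{eq:crude} follows.

Let $S$ be of Lie type over $\F_q$ with $q=p^f$, of rank $r$ and with $N$ positive roots. Then $D$ is a Sylow $p$-subgroup \cite{Hum71}, so $|D|=q^N$ and $r\geq2$. In types $A_2$ and ${}^2A_2$ we have $k(S)\leq q^2+q+10$ \cite{SF73} and $|\Out(S)|\leq6f$. The product of these bounds is at most $q^3$ for $q\geq11$. In the other types, $k(S)\leq27.2\,q^r$ \cite{FG12}, and $27.2\,|\Out(S)|\leq q^{N-r}$. The closest cases are $B_2$, where $|\Out(S)|=2f$ and $N-r=2$, and $A_3$ and ${}^2A_3$, where $|\Out(S)|\leq8f$ and $N-r=3$. Both bounds for $k(S)$ exceed $p$, so \eqref{eq:crude} holds.

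Finally, let $S$ be of Lie type in characteristic different from $p$. Its Sylow $p$-subgroups are non-abelian, so $p$ divides the order of the Weyl group. As $p\geq11$, the group $S$ is classical of rank at least $10$, and has no exceptional covers. Proposition~\ref{prop:classical} applies.

The last assertion of the theorem now follows from Theorem~A.
\end{proof}

\subsection{Consequences for all primes}

The first corollary uses neither (AWC) nor the classification.

\begin{corollary}
Let $B$ be a $p$-block of $G$ with defect group $D$, and put $Q=O_p(G)$. Then
\[
 k(B)\leq|Q|\bigl(\tfrac14|D:Q|^2+1\bigr).
\]
If $D/Q$ is cyclic, then $k(B)\leq|D|$.
\end{corollary}
\begin{proof}
Apply Theorem~C, with \cite{BF59} and the theory of blocks with cyclic defect groups.
\end{proof}

\begin{corollary}
Assume \textup{(AWC)}. Let $B$ be a $p$-block with defect group $D$ and fusion system $\FF$. If $D/O_p(\FF)$ is abelian, then $k(B)\leq|D|$.
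\end{corollary}
\begin{proof}
If $D$ is abelian, then $D\nrm\FF$. Proposition~\ref{prop:awc} and Theorem~C with $Q=D$ give the inequality, since the blocks $\beta$ have defect zero. In general, apply the same two results with $Q=O_p(\FF)$. The blocks $\beta$ then have abelian defect groups of order at most $|D:Q|$.
\end{proof}

\subsection{A non-coprime form of the $k(GV)$-theorem}

\begin{corollary}
Assume \textup{(AWC)} and let $p\geq11$. If $V$ is a finite faithful $\F_pH$-module for an arbitrary finite group $H$, then $k(V\rtimes H)\leq|V|\,|H|_p$.
\end{corollary}
\begin{proof}
The normal $p$-subgroup $V$ is self-centralizing, so $V\rtimes H$ has only one block. Apply Theorem~B.
\end{proof}

\begin{thebibliography}{GMRS04}
\small
\bibitem[AKO11]{AKO11} M. Aschbacher, R. Kessar and B. Oliver, \emph{Fusion Systems in Algebra and Topology}, Cambridge Univ. Press, 2011.
\bibitem[Bra63]{Bra63} R. Brauer, Representations of finite groups, in \emph{Lectures on Modern Mathematics} I, Wiley, 1963, 133--175.
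\bibitem[BF59]{BF59} R. Brauer and W. Feit, On the number of irreducible characters of finite groups in a given block, \emph{Proc. Nat. Acad. Sci. USA} 45 (1959), 361--365.
\bibitem[Bro86]{Bro86} M. Brou\'e, Les $\ell$-blocs des groupes $\GL(n,q)$ et $\mathrm U(n,q^2)$ et leurs structures locales, \emph{Ast\'erisque} 133--134 (1986), 159--188.
\bibitem[CE94]{CE94} M. Cabanes and M. Enguehard, On unipotent blocks and their ordinary characters, \emph{Invent. Math.} 117 (1994), 149--164.
\bibitem[CE99]{CE99} M. Cabanes and M. Enguehard, On fusion in unipotent blocks, \emph{Bull. London Math. Soc.} 31 (1999), 143--148.
\bibitem[Che26a]{Che26a} S. Chen, A Galois-equivariant Dade--Glauberman--Nagao correspondence with central defect, arXiv:2609.37558.
\bibitem[Che26b]{Che26b} S. Chen, A reduction theorem for the Alperin--McKay--Navarro conjecture, arXiv:2609.33507.
\bibitem[Dad73]{Dad73} E. C. Dade, Block extensions, \emph{Illinois J. Math.} 17 (1973), 198--272.
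\bibitem[DM91]{DM91} F. Digne and J. Michel, \emph{Representations of Finite Groups of Lie Type}, Cambridge Univ. Press, 1991.
\bibitem[Dix67]{Dix67} J. D. Dixon, The Fitting subgroup of a linear solvable group, \emph{J. Austral. Math. Soc.} 7 (1967), 417--424.
\bibitem[Eng13]{Eng13} M. E. Enguehard, Towards a Jordan decomposition of blocks of finite reductive groups, arXiv:1312.0106; revised version of \emph{J. Algebra} 319 (2008), 1035--1115.
\bibitem[FS82]{FS82} P. Fong and B. Srinivasan, The blocks of finite general linear and unitary groups, \emph{Invent. Math.} 69 (1982), 109--153.
\bibitem[FS89]{FS89} P. Fong and B. Srinivasan, The blocks of finite classical groups, \emph{J. Reine Angew. Math.} 396 (1989), 122--191.
\bibitem[FG12]{FG12} J. Fulman and R. Guralnick, Bounds on the number and sizes of conjugacy classes in finite Chevalley groups with applications to derangements, \emph{Trans. Amer. Math. Soc.} 364 (2012), 3023--3070.
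\bibitem[Gal70]{Gal70} P. X. Gallagher, The number of conjugacy classes in a finite group, \emph{Math. Z.} 118 (1970), 175--179.
\bibitem[GMRS04]{GMRS04} D. Gluck, K. Magaard, U. Riese and P. Schmid, The solution of the $k(GV)$-problem, \emph{J. Algebra} 279 (2004), 694--719.
\bibitem[Gow93]{Gow93} R. Gow, On the number of characters in a block and the $k(GV)$ problem for self-dual $V$, \emph{J. London Math. Soc.} 48 (1993), 441--451.
\bibitem[GM13]{GM13} R. M. Guralnick and A. Mar\'oti, On the non-coprime $k(GV)$ problem, arXiv:1305.2725.
\bibitem[GT05]{GT05} R. M. Guralnick and P. H. Tiep, The non-coprime $k(GV)$ problem, \emph{J. Algebra} 293 (2005), 185--242.
\bibitem[Hum71]{Hum71} J. E. Humphreys, Defect groups for finite groups of Lie type, \emph{Math. Z.} 119 (1971), 149--152.
\bibitem[IR90]{IR90} K. Ireland and M. Rosen, \emph{A Classical Introduction to Modern Number Theory}, 2nd ed., Springer, 1990.
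\bibitem[KLLS19]{KLLS19} R. Kessar, M. Linckelmann, J. Lynd and J. Semeraro, Weight conjectures for fusion systems, \emph{Adv. Math.} 357 (2019), 106825.
\bibitem[KS08]{KS08} R. Kessar and R. Stancu, A reduction theorem for fusion systems of blocks, \emph{J. Algebra} 319 (2008), 806--823.
\bibitem[Kn\"o84]{Kno84} R. Kn\"orr, On the number of characters in a $p$-block of a $p$-solvable group, \emph{Illinois J. Math.} 28 (1984), 181--210.
\bibitem[Kon63]{Kon63} T. Kondo, On Gaussian sums attached to the general linear groups over finite fields, \emph{J. Math. Soc. Japan} 15 (1963), 244--255.
\bibitem[LS23]{LS23} T.-J. Li and J. Shotton, On endomorphism algebras of Gelfand--Graev representations II, \emph{Bull. London Math. Soc.} 55 (2023).
\bibitem[Lin18]{Lin18} M. Linckelmann, \emph{The Block Theory of Finite Group Algebras} I, II, Cambridge Univ. Press, 2018.
\bibitem[Mal18]{Mal18} G. Malle, On a minimal counterexample to Brauer's $k(B)$-conjecture, \emph{Israel J. Math.} 228 (2018), 527--556.
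\bibitem[Mur00]{Mur00} M. Murai, A remark on Brauer's $k(B)$-conjecture, \emph{RIMS K\=oky\=uroku} 1140 (2000).
\bibitem[Mur13]{Mur13} M. Murai, On blocks of normal subgroups of finite groups, \emph{Osaka J. Math.} 50 (2013), 1007--1020.
\bibitem[Nag62]{Nag62} H. Nagao, On a conjecture of Brauer for $p$-solvable groups, \emph{J. Math. Osaka City Univ.} 13 (1962), 35--38.
\bibitem[Nav98]{Nav98} G. Navarro, \emph{Characters and Blocks of Finite Groups}, Cambridge Univ. Press, 1998.
\bibitem[Ols84]{Ols84} J. B. Olsson, On the number of characters in blocks of finite general linear, unitary and symmetric groups, \emph{Math. Z.} 186 (1984), 41--47.
\bibitem[Ols93]{Ols93} J. B. Olsson, \emph{Combinatorics and Representations of Finite Groups}, Universit\"at Essen, 1993.
\bibitem[OAI26]{OAI26} OpenAI, The blockwise Alperin weight conjecture, preprint, September 2026, \url{github.com/openai/math}.
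\bibitem[Riz18]{Riz18} N. Rizo, $p$-blocks relative to a character of a normal subgroup, \emph{J. Algebra} 514 (2018), 254--272.
\bibitem[RT96]{RT96} G. R. Robinson and J. G. Thompson, On Brauer's $k(B)$-problem, \emph{J. Algebra} 184 (1996), 1143--1160.
\bibitem[Sam14]{Sam14} B. Sambale, \emph{Blocks of Finite Groups and Their Invariants}, Lecture Notes in Math. 2127, Springer, 2014.
\bibitem[SF73]{SF73} W. A. Simpson and J. S. Frame, The character tables for $\mathrm{SL}(3,q)$, $\mathrm{SU}(3,q^2)$, $\mathrm{PSL}(3,q)$, $\mathrm{PSU}(3,q^2)$, \emph{Canad. J. Math.} 25 (1973), 486--494.
\end{thebibliography}
\end{document}
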